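# A separable Dowker space in ZFC

Claude

*Autonomous unpublished manuscript*

## Annotated Content

**§1 There is a separable Dowker space**

[From a ladder system with labels, similar to the witnesses used by Shelah to refute higher forcing axioms, we build a Dowker space whose initial segments are clopen and Lindelöf. Such a system exists on $\aleph_2$. We deduce, in ZFC, that there is a separable Dowker space of cardinality and weight at most $\aleph_2$.]

**§2 $\square(\lambda)$ gives locally compact and first countable Dowker spaces**

[This holds for every regular $\lambda>\aleph_1$. No guessing principle or cardinal arithmetic is assumed.]

## §1 There is a separable Dowker space

**1.1 Definition.**

1) Spaces are Hausdorff. A *Dowker space* is a normal space which is not countably paracompact. Recall from [Do] that in a countably paracompact space, if $D_0\supseteq D_1\supseteq\dots$ are closed and have empty intersection, then there are open $U_n\supseteq D_n$ with empty intersection.

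2) A space is *$\omega_1$-compact* if all its closed discrete subsets are countable.

3) For a set $C$ of ordinals, $\operatorname{acc}(C)=\{\delta:0<\delta=\sup(C\cap\delta)<\sup C\}$.

After constructing the first ZFC Dowker space [Ru], Rudin asked for small examples, and in particular for a separable one; see the introduction of [We], and [Pe]. We answer this question in ZFC, see 1.11.

Separable examples were known under additional axioms, for instance CH [JKR], or Martin's Axiom together with a diamond principle [We]. After Rudin's space came the ZFC examples of Balogh [Ba], of cardinality $2^{\aleph_0}$, and of Kojman and Shelah [KS], of cardinality $\aleph_{\omega+1}$. Very recently a Dowker $P$-space of cardinality $\aleph_2$ was obtained in ZFC [P26]. None of these four spaces is separable.

Our proof passes through a Dowker $P$-space of cardinality $\aleph_2$. We claim no priority for the existence of such a space, and we have not compared our construction with that of [P26]. The property we need is that its initial segments are clopen and Lindelöf. This lets us attach a countable dense set without losing normality or raising the weight.

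Our ladder systems resemble those of [Sh, §1]. There a *$\lambda$-witness* is a system of ladders $C_\beta$, each labelled by a stationary set which it avoids. An ordinal below $\beta$ either lies in a gap of $C_\beta$ or inherits both ladder and label from $\beta$. Shelah uses this alternative to control the limit stages of a forcing. We use a similar one to control the limit points of a topology.

Several ingredients are borrowed. Walks on ordinals are due to Todorčević [To]. Colourings derived from such labels are studied by Lambie-Hanson and Rinot [LR]. Obtaining normality from the absence of disjoint unbounded closed sets follows de Caux [dC].

**1.2 Definition.** Let $\lambda>\aleph_1$ be regular. We call $\mathbf w=(\bar C,S,h)$ a *labelled witness on $\lambda$* if:

- (a) $\bar C=\langle C_\beta:\beta<\lambda\rangle$, where $C_0=\emptyset$, $C_{\beta+1}=\{\beta\}$, and $C_\beta$ is a club of $\beta$ for limit $\beta>0$;
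- (b) $S$ is a set of nonzero limit ordinals below $\lambda$, containing all those of uncountable cofinality;
- (c) $h:\lambda\to\omega$;
- (d) if $\delta\in S\cap\operatorname{acc}(C_\beta)$, then $C_\delta=C_\beta\cap\delta$ and $h(\delta)=h(\beta)$;
- (e) for every $n<\omega$ the set $\{\delta\in S:h(\delta)\ge n\}$ is stationary in $\lambda$.

**1.3 Observation.** There is a labelled witness on $\omega_2$.

*Proof.* Choose $\bar C$ as in (a), with $C_\beta$ of order type $\operatorname{cf}(\beta)$ for limit $\beta$. Let $S=\{\delta<\omega_2:\operatorname{cf}(\delta)=\omega_1\}$. Split $S$ into stationary sets $S_n$ for $n<\omega$. Let $h$ be $n$ on $S_n$ and $0$ outside $S$.

If $\delta\in S$ and $\delta<\beta$, then $C_\beta\cap\delta$ is countable, hence bounded in $\delta$. So (d) holds vacuously, and the other clauses are clear. $\square_{1.3}$

Until the end of 1.10, fix a labelled witness $\mathbf w$ on $\lambda$.

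**1.4 Definition.**

1) For $\xi\le\beta<\lambda$ define $\rho(\xi,\beta)<\omega$ by recursion on $\beta$. Put $\rho(\beta,\beta)=0$, and for $\xi<\beta$ put
$$\rho(\xi,\beta)=\max\{h(\beta),\ \rho(\xi,\min(C_\beta\setminus\xi))\}.$$
In particular $\rho(\xi,\beta)\ge h(\beta)$ whenever $\xi<\beta$.

2) Let $X=X_{\mathbf w}=\lambda\times\omega$ and $X_\beta=(\beta+1)\times\omega$. A subset of $X$ is *bounded* if it is included in some $X_\beta$. Define $\pi_\beta:X_\beta\to\omega$ by
$$\pi_\beta(\xi,m)=\max\{m,\rho(\xi,\beta)\}.$$

3) For $\gamma<\delta<\lambda$ and $n<\omega$ let
$$N(\gamma,\delta,n)=\{x\in X_\delta\setminus X_\gamma:\pi_\delta(x)=n\}.$$
Since $\pi_\delta(\delta,m)=m$, the only point of this set with first coordinate $\delta$ is $(\delta,n)$.

4) A set $U\subseteq X$ is *open* if for every $(\delta,n)\in U$ with $\delta\in S$ there is $\gamma<\delta$ such that $N(\gamma,\delta,n)\subseteq U$. This defines a topology, because $N(\gamma,\delta,n)$ decreases as $\gamma$ increases.

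5) Let $D_n=\{(\xi,m)\in X:m\ge n\}$.

**1.5 Claim.** Let $\delta\in S$ and $\delta\le\beta<\lambda$.

1) If $\delta\in\operatorname{acc}(C_\beta)$, then $\rho(\xi,\beta)=\rho(\xi,\delta)$ for all $\xi<\delta$.

2) There is $\gamma<\delta$ such that for all $\xi\in(\gamma,\delta]$,
$$\rho(\xi,\beta)=\max\{\rho(\xi,\delta),\rho(\delta,\beta)\}.$$

*Proof.* 1) By 1.2(d) we have $h(\delta)=h(\beta)$ and $\min(C_\beta\setminus\xi)=\min(C_\delta\setminus\xi)$.

2) We use induction on $\beta$. The equation is trivial if $\beta=\delta$ or $\xi=\delta$, so let $\beta>\delta$.

*Case 1: $\gamma_0:=\sup(C_\beta\cap\delta)<\delta$.* Let $\beta'=\min(C_\beta\setminus\delta)$, so $\delta\le\beta'<\beta$. For every $\xi\in(\gamma_0,\delta]$ we have $\min(C_\beta\setminus\xi)=\beta'$. By the induction hypothesis for $\beta'$, all sufficiently large $\xi<\delta$ satisfy
$$\rho(\xi,\beta)=\max\{h(\beta),\rho(\xi,\delta),\rho(\delta,\beta')\}=\max\{\rho(\xi,\delta),\rho(\delta,\beta)\}.$$

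*Case 2: $\sup(C_\beta\cap\delta)=\delta$.* Then $\delta\in\operatorname{acc}(C_\beta)\subseteq C_\beta$, so $\rho(\delta,\beta)=h(\beta)=h(\delta)$. By part (1), every $\xi<\delta$ satisfies
$$\rho(\xi,\beta)=\rho(\xi,\delta)\ge h(\delta)=\rho(\delta,\beta).\qquad\square_{1.5}$$

**1.6 Claim.**

1) The sets $X_\beta$, $\pi_\beta^{-1}\{n\}$ and $N(\gamma,\delta,n)$ are clopen.

2) The space $X$ is Hausdorff and has a base of at most $\lambda$ clopen sets. For $\delta\in S$, the sets $N(\gamma,\delta,n)$ with $\gamma<\delta$ form a local base at $(\delta,n)$. All other points are isolated.

3) Let $\delta\in S$, $A\subseteq X$ and $n<\omega$. If
$$\{\xi<\delta:\text{for some }m,\ (\xi,m)\in A\text{ and }\pi_\delta(\xi,m)=n\}$$
is unbounded in $\delta$, then $(\delta,n)\in\overline A$. The converse holds when $(\delta,n)\notin A$.

4) The sets $D_n$ are closed, unbounded and decreasing, and they have empty intersection.

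*Proof.* 1) The set $X_\beta$ is open because $N(\gamma,\delta,n)\subseteq X_\delta$. It is closed because $N(\beta,\delta,n)$ misses it whenever $\delta>\beta$.

Let $(\delta,m)\in X_\beta$ with $\delta\in S$, and take $\gamma$ from 1.5(2). Every $(\xi,l)\in N(\gamma,\delta,m)$ satisfies
$$\pi_\beta(\xi,l)=\max\{l,\rho(\xi,\delta),\rho(\delta,\beta)\}=\max\{m,\rho(\delta,\beta)\}=\pi_\beta(\delta,m).$$
So the fibres of $\pi_\beta$ are open. They partition the clopen set $X_\beta$, so they are clopen. Finally, $N(\gamma,\delta,n)=\pi_\delta^{-1}\{n\}\setminus X_\gamma$.

2) Points with first coordinates $\xi<\eta$ are separated by $X_\xi$. Distinct points with the same first coordinate $\xi$ lie in different fibres of $\pi_\xi$. The rest follows from (1) and the definition of the topology.

3) This is immediate from (2).

4) Every $(\xi,l)\in N(\gamma,\delta,m)$ has $l\le m$, so $X\setminus D_n$ is open. The rest is clear. $\square_{1.6}$

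**1.7 Claim.** Every $X_\beta$ is Lindelöf.

*Proof.* We use induction on $\beta$. If $\beta$ is zero, a successor, or of cofinality $\omega$, then $X_\beta$ is the union of $\{\beta\}\times\omega$ and countably many sets $X_\gamma$ with $\gamma<\beta$. So it is Lindelöf.

Suppose $\operatorname{cf}(\beta)>\omega$, so $\beta\in S$. Let $\mathcal U$ be an open cover of $X_\beta$. For each $n$ choose $U_n\in\mathcal U$ and $\gamma_n<\beta$ with $N(\gamma_n,\beta,n)\subseteq U_n$. Then $\gamma=\sup_n\gamma_n<\beta$. Every $x\in X_\beta\setminus X_\gamma$ belongs to $U_n$ for $n=\pi_\beta(x)$. The remaining set $X_\gamma$ is Lindelöf by induction. $\square_{1.7}$

**1.8 Claim.** Any two unbounded closed subsets $H_0,H_1$ of $X$ intersect.

*Proof.* We first arrange that the two sets contain points over the same ordinals. For $i<2$ choose $m_i$ such that $B_i=\{\xi:(\xi,m_i)\in H_i\}$ is unbounded in $\lambda$. Since $\lambda>\aleph_1$ is regular, the set
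$$T=\{\delta<\lambda:\operatorname{cf}(\delta)=\omega_1\text{ and }\delta=\sup(B_0\cap\delta)=\sup(B_1\cap\delta)\}$$
is unbounded. It is included in $S$.

Let $\delta\in T$ and $i<2$. As $\operatorname{cf}(\delta)>\omega$, the function $\xi\mapsto\pi_\delta(\xi,m_i)$ takes some value $k_i(\delta)$ on an unbounded subset of $B_i\cap\delta$. By 1.6(3), $(\delta,k_i(\delta))\in H_i$. So there are an unbounded $B\subseteq T$ and $k_0,k_1<\omega$ such that

$(*)_1$ $\quad B\times\{k_0\}\subseteq H_0$ and $B\times\{k_1\}\subseteq H_1$.

Let $k=\max\{k_0,k_1\}$. By 1.2(e), the set
$$W=\{\beta\in S:h(\beta)\ge k\text{ and }\beta=\sup(B\cap\beta)\}$$
is unbounded. Choose $\alpha<\lambda$ of cofinality $\omega_1$ with $\alpha=\sup(W\cap\alpha)$. Then $\alpha\in S$, and

$(*)_2$ $\quad\{\delta\in B\cap\alpha:\rho(\delta,\alpha)\ge k\}$ is unbounded in $\alpha$.

[Why? Let $\beta\in W\cap\alpha$. By 1.5(2), all sufficiently large $\delta<\beta$ satisfy $\rho(\delta,\alpha)\ge\rho(\delta,\beta)\ge h(\beta)\ge k$, and $B$ is unbounded in $\beta$.]

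Since $\operatorname{cf}(\alpha)>\omega$, there is a single $n\ge k$ such that $\rho(\delta,\alpha)=n$ for unboundedly many $\delta\in B\cap\alpha$. Each such $\delta$ satisfies
$$\pi_\alpha(\delta,k_0)=\pi_\alpha(\delta,k_1)=n.$$
By $(*)_1$ and 1.6(3), $(\alpha,n)\in H_0\cap H_1$. $\square_{1.8}$

**1.9 Conclusion.** $X$ is an $\omega_1$-compact Dowker space of cardinality $\lambda$ and weight at most $\lambda$.

*Proof.* Let $H,K$ be disjoint closed sets. By 1.8 we may assume that $H\subseteq X_\beta$ for some $\beta$. The clopen subspace $X_\beta$ is regular and Lindelöf, hence normal. So there are disjoint open $U,V\subseteq X_\beta$ with $H\subseteq U$ and $K\cap X_\beta\subseteq V$. Then $U$ and $V\cup(X\setminus X_\beta)$ separate $H$ from $K$. Thus $X$ is normal.

Suppose $U_n\supseteq D_n$ is open for each $n$. The closed set $X\setminus U_n$ misses $D_n$, so it is bounded by 1.8. The union of these countably many sets is bounded, so $\bigcap_nU_n\ne\emptyset$. Thus $X$ is not countably paracompact.

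Every subset of $X$ of size $\aleph_1$ is bounded, so by 1.7 it cannot be closed discrete. The weight is bounded by 1.6(2). $\square_{1.9}$

The next claim uses a classical device, going back to Bing [Bi], of adjoining isolated points from a Cantor cube. Because of 1.7 we have to extend only $\lambda$ clopen sets, rather than one for each pair of disjoint closed sets.

**1.10 Claim.** Assume $\lambda\le2^{\aleph_0}$. Then $X$ is a closed subspace of an $\omega_1$-compact Dowker space $Y$ of weight at most $\lambda$, such that $Y\setminus X$ is a countable dense set of isolated points.

*Proof.* Let $\mathcal B$ be a base for $X$ of size $\lambda$ which consists of clopen sets and contains every $X_\beta$. Let $Q$ be a countably infinite set disjoint from $X$.

By the Fichtenholz–Kantorovich theorem there is an independent family of $2^{\aleph_0}$ subsets of $Q$. So we can choose $A_B\subseteq Q$ for $B\in\mathcal B$ such that, for all disjoint finite $\mathcal F_0,\mathcal F_1\subseteq\mathcal B$, the set
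$$Q\cap\bigcap_{B\in\mathcal F_0}A_B\ \setminus\bigcup_{B\in\mathcal F_1}A_B$$
is infinite.

Let $Y=X\cup Q$ and $B^*=B\cup A_B$. Give $Y$ the topology generated by the sets $B^*$ for $B\in\mathcal B$, the singletons $\{q\}$ for $q\in Q$, and the complements of all these sets.

$(*)_1$ $Y$ is regular and has weight at most $\lambda$. The set $X$ is closed in $Y$ and inherits its original topology.

[Why? The generating sets are clopen and separate points. The set $Q$ is open. The traces on $X$ of the generating sets are open in $X$ and include the base $\mathcal B$.]

$(*)_2$ $Q$ is dense in $Y$.

[Why? A basic neighbourhood of $x\in X$ has the form
$$\bigcap_{B\in\mathcal F_0}B^*\setminus\Bigl(F\cup\bigcup_{B\in\mathcal F_1}B^*\Bigr),$$
where $F\subseteq Q$ and $\mathcal F_0,\mathcal F_1\subseteq\mathcal B$ are finite. The point $x$ belongs to every member of $\mathcal F_0$ and to no member of $\mathcal F_1$, so these two families are disjoint. By independence the neighbourhood meets $Q$.]

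$(*)_3$ $Y$ is normal.

[Why? Let $H,K\subseteq Y$ be closed and disjoint. By 1.8 we may assume that $H\cap X\subseteq X_\beta$ for some $\beta$. The set $L=(X_\beta)^*$ is clopen in $Y$. It is the union of $X_\beta$ and a countable set, so it is Lindelöf by 1.7, and hence normal. Choose disjoint open $U,V\subseteq L$ with $H\cap L\subseteq U$ and $K\cap L\subseteq V$. The set $H\setminus L$ is included in $Q$, so it is open. Hence
$$U\cup(H\setminus L)\qquad\text{and}\qquad V\cup\bigl(Y\setminus(L\cup H)\bigr)$$
are disjoint open sets containing $H$ and $K$ respectively.]

Countable paracompactness passes to closed subspaces, so by 1.9 the space $Y$ is not countably paracompact. It is $\omega_1$-compact because $X$ is $\omega_1$-compact and $Q$ is countable. $\square_{1.10}$

**1.11 Conclusion (ZFC).** There is a Dowker space $Y$ such that:

- $(\alpha)$ $Y$ is separable;
- $(\beta)$ $Y$ has cardinality and weight at most $\aleph_2$;
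- $(\gamma)$ $Y$ is $\omega_1$-compact and collectionwise normal.

*Proof.* If $2^{\aleph_0}\ge\aleph_2$, apply 1.10 to the labelled witness of 1.3.

Otherwise CH holds. Juhász, Kunen and Rudin [JKR, §2] proved that CH implies the existence of a first countable, hereditarily separable Dowker space of cardinality $\aleph_1$. Such a space has weight at most $\aleph_1$ and is $\omega_1$-compact.

In both cases $\omega_1$-compactness makes every discrete family of nonempty closed sets countable. In a normal space a countable discrete family of closed sets can be separated by disjoint open sets. So $Y$ is collectionwise normal. $\square_{1.11}$

## §2 $\square(\lambda)$ gives locally compact and first countable Dowker spaces

Good [Go] constructed a first countable, locally compact Dowker space from a $\clubsuit$-principle on a non-reflecting stationary set. Weaker guessing principles which yield Dowker spaces are discussed in [RST]. We show that, if the two properties are sought separately, a square principle alone is enough.

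In 1.3 every member of $S$ below $\beta$ fell into a gap of $C_\beta$. Here we use the other side of the alternative, inheritance of the label, in order to put all limit ordinals into $S$.

Recall that $\square(\lambda)$ asserts the existence of clubs $C_\beta\subseteq\beta$, for the nonzero limit ordinals $\beta<\lambda$, such that:

- $C_\delta=C_\beta\cap\delta$ whenever $\delta\in\operatorname{acc}(C_\beta)$;
- there is no *thread*, that is, no club $C\subseteq\lambda$ with $C\cap\delta=C_\delta$ for all $\delta\in\operatorname{acc}(C)$.

**2.1 Claim.** Assume that $\lambda>\aleph_1$ is regular and $\square(\lambda)$ holds. Then:

- (a) there is a locally compact, $\omega_1$-compact Dowker space of cardinality $\lambda$;
- (b) there is a first countable, $\omega_1$-compact Dowker space of cardinality $\lambda$.

*Proof.*

**Stage A: There is a labelled witness on $\lambda$ in which $S$ is the set of all nonzero limit ordinals below $\lambda$.**

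This splitting argument is known, see [Ri]; we include it for completeness. Fix a $\square(\lambda)$-sequence $\langle C_\beta\rangle$. For $i<\lambda$ and limit $\beta>i$ let $f_i(\beta)=\min(C_\beta\setminus i)<\beta$. Let $J_i$ be the set of $j$ such that $f_i^{-1}\{j\}$ is stationary.

Suppose that every $J_i$ is finite, and choose $g(i)<\lambda$ with $J_i\subseteq g(i)$. By Fodor's lemma there is a club $E_i$ of limit ordinals above $i$ on which $f_i<g(i)$. Let $E$ be the club of nonzero limit ordinals $\beta$ such that $\beta\in E_i$ and $g(i)<\beta$ for all $i<\beta$.

Take $\delta<\beta$ in $E$. Every $i<\delta$ satisfies $i\le f_i(\beta)<g(i)<\delta$. So $\delta\in\operatorname{acc}(C_\beta)$, and $C_\delta=C_\beta\cap\delta$. Hence $C=\bigcup_{\beta\in E}C_\beta$ is a club with $C\cap\beta=C_\beta$ for all $\beta\in E$. Given $\delta\in\operatorname{acc}(C)$, choose $\beta\in E$ above $\delta$. Then $\delta\in\operatorname{acc}(C_\beta)$, so $C_\delta=C\cap\delta$. Thus $C$ is a thread, a contradiction.

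So fix $i$ and distinct $j_n\in J_i$ for $n<\omega$. For limit $\beta>i$ put $C'_\beta=C_\beta\setminus i$, and for nonzero limit $\beta\le i$ put $C'_\beta=C_\beta$. Complete the sequence as in 1.2(a). Let $h(\beta)=n$ if $\beta>i$ is a limit ordinal and $f_i(\beta)=j_n$, and let $h(\beta)=0$ otherwise.

Clause 1.2(e) holds by the choice of the $j_n$. For 1.2(d), let $\delta\in\operatorname{acc}(C'_\beta)$. If $\beta\le i$, both ladders are unchanged and both labels are $0$. If $\beta>i$, then $\delta>i$ and $C'_\delta=C'_\beta\cap\delta$. These two sets have the same minimum, so $h(\delta)=h(\beta)$.

Let $X$ be the space of this witness. By 1.9 it is an $\omega_1$-compact Dowker space of cardinality $\lambda$.

**Stage B: $X$ is locally compact, so (a) holds.**

Fix $\beta<\lambda$ and $n<\omega$, and let
$$K=K(\beta,n)=\{x\in X_\beta:\pi_\beta(x)\le n\}.$$
This is a clopen neighbourhood of $(\beta,n)$. We show by induction on $\delta\le\beta$ that $K\cap X_\delta$ is compact. Since $K$ has only finitely many points with any given first coordinate, the zero and successor steps are immediate.

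Let $\delta$ be a nonzero limit ordinal, so $\delta\in S$. By 1.5(2) there is $\gamma_0<\delta$ such that
$$\pi_\beta(x)=\max\{\pi_\delta(x),\rho(\delta,\beta)\}\qquad\text{for all }x\in X_\delta\setminus X_{\gamma_0}.$$
If $\rho(\delta,\beta)>n$, then $K\cap X_\delta=K\cap X_{\gamma_0}$, which is compact by induction. Otherwise, for every $\gamma\in[\gamma_0,\delta)$,
$$K\cap X_\delta=(K\cap X_\gamma)\cup\bigcup_{l\le n}N(\gamma,\delta,l).$$
Given an open cover of $K\cap X_\delta$, choose $\gamma$ so large that each of these $n+1$ sets $N(\gamma,\delta,l)$ lies in a member of the cover. The set $K\cap X_\gamma$ is compact by induction, so there is a finite subcover.

**Stage C: A first countable subspace.**

Let $Z$ be the subspace of all $(\xi,m)\in X$ such that $\xi$ is zero, a successor, or of cofinality $\omega$. It has cardinality $\lambda$, and it is first countable by 1.6(2). We claim:

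$\boxtimes$ $\quad$ Disjoint closed subsets of $Z$ have disjoint closures in $X$.

Let $H_0,H_1$ be such sets, and suppose that $(\alpha,n)$ lies in both closures. Then $(\alpha,n)\notin Z$, so $\operatorname{cf}(\alpha)>\omega$. By 1.6(3), for $i<2$ the set
$$A_i=\{\xi<\alpha:\text{for some }m,\ (\xi,m)\in H_i\text{ and }\pi_\alpha(\xi,m)=n\}$$
is unbounded in $\alpha$. Choose $\eta$ of cofinality $\omega$ in the club $\operatorname{acc}(C_\alpha)\cap\operatorname{acc}(A_0)\cap\operatorname{acc}(A_1)$ of $\alpha$.

By 1.5(1), $\pi_\alpha$ and $\pi_\eta$ agree on $\eta\times\omega$. So by 1.6(3) the point $(\eta,n)$ lies in the closures of both $H_0$ and $H_1$. This point is in $Z$, so it belongs to $H_0\cap H_1$, a contradiction.

**Stage D: $Z$ is as required in (b).**

Since $X$ is normal, $\boxtimes$ shows that $Z$ is normal. By $\boxtimes$ and 1.8, any two unbounded closed subsets of $Z$ intersect. The sets $D_n\cap Z$ are unbounded and closed in $Z$, and they decrease to the empty set. So the argument of 1.9 shows that $Z$ is not countably paracompact.

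Finally, let $A\subseteq Z$ have size $\aleph_1$. Then $A\subseteq X_\beta=\bigcup_nK(\beta,n)$ for some $\beta$. So some countably infinite $A'\subseteq A$ lies in a compact set $K(\beta,n)$, and has an accumulation point $(\delta,l)\in X$. By 1.6(3), applied to $A'\setminus\{(\delta,l)\}$, we have $\operatorname{cf}(\delta)=\omega$. Thus $(\delta,l)\in Z$, and $Z$ is $\omega_1$-compact. $\square_{2.1}$

**2.2 Conclusion.** Let $\lambda>\aleph_1$ be regular. Spaces as in 2.1(a) and 2.1(b) exist in each of the following cases:

1) $\lambda$ is not weakly compact in $L$;

2) there is a $\lambda$-witness in the sense of [Sh, §1].

In particular, unless $\omega_2$ is weakly compact in $L$, there are a locally compact Dowker space and a first countable Dowker space of cardinality $\aleph_2$.

*Proof.* 1) A regular uncountable cardinal which is not weakly compact in $L$ satisfies $\square(\lambda)$, see [To].

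2) A $\lambda$-witness is a sequence $\langle(S_\beta,C_\beta):\beta<\lambda\rangle$ with the following properties. Each $S_\beta$ is a stationary set of limit ordinals below $\lambda$. Each $C_\beta$ is a closed subset of $\beta$, disjoint from $S_\beta$, and unbounded in $\beta$ when $\beta$ is a limit. If $\gamma\in C_\beta$, then $C_\gamma=C_\beta\cap\gamma$ and $S_\gamma=S_\beta$.

Suppose that $C$ is a thread through the $C_\beta$. For $\delta<\beta$ in $\operatorname{acc}(C)$ we have $\delta\in C_\beta$, so $S_\delta=S_\beta$. This common stationary set misses $C\cap\beta=C_\beta$ for every $\beta\in\operatorname{acc}(C)$. Hence it misses the club $C$, which is impossible. So $\square(\lambda)$ holds. $\square_{2.2}$

We do not decide whether ZFC alone yields a first countable or a locally compact Dowker space. By 2.1, the nonexistence of either kind implies that $\square(\lambda)$ fails for every regular $\lambda>\aleph_1$.

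## References

[Ba] Z. T. Balogh, A small Dowker space in ZFC, *Proc. Amer. Math. Soc.* 124 (1996), 2555–2560.

[Bi] R. H. Bing, Metrization of topological spaces, *Canad. J. Math.* 3 (1951), 175–186.

[dC] P. de Caux, A collectionwise normal weakly $\theta$-refinable Dowker space which is neither irreducible nor realcompact, *Topology Proc.* 1 (1976), 67–77.

[Do] C. H. Dowker, On countably paracompact spaces, *Canad. J. Math.* 3 (1951), 219–224.

[Go] C. Good, Large cardinals and small Dowker spaces, *Proc. Amer. Math. Soc.* 123 (1995), 263–272.

[JKR] I. Juhász, K. Kunen and M. E. Rudin, Two more hereditarily separable non-Lindelöf spaces, *Canad. J. Math.* 28 (1976), 998–1005.

[KS] M. Kojman and S. Shelah, A ZFC Dowker space in $\aleph_{\omega+1}$: an application of pcf theory to topology, *Proc. Amer. Math. Soc.* 126 (1998), 2459–2465.

[LR] C. Lambie-Hanson and A. Rinot, Knaster and friends III: Subadditive colorings, arXiv:2106.10730.

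[P26] *A Dowker $P$-space of cardinality $\aleph_2$ in ZFC*, preprint, arXiv:2612.09821 (2026).

[Pe] E. Pearl (ed.), *Problems from Topology Proceedings*, arXiv:math/0312456.

[Ri] A. Rinot, Chain conditions of products, and weakly compact cardinals, *Bull. Symbolic Logic* 20 (2014), 293–314.

[RST] A. Rinot, R. Shalev and S. Todorčević, A new small Dowker space, arXiv:2209.10504.

[Ru] M. E. Rudin, A normal space $X$ for which $X\times I$ is not normal, *Fund. Math.* 73 (1971), 179–186.

[Sh] S. Shelah, Forcing axiom failure for any $\lambda>\aleph_1$, *Arch. Math. Logic* 43 (2004), 285–295.

[To] S. Todorčević, Partitioning pairs of countable ordinals, *Acta Math.* 159 (1987), 261–294.

[We] W. Weiss, Small Dowker spaces, *Pacific J. Math.* 94 (1981), 485–492.
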